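\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\DD}{\mathbb D}
\newcommand{\CC}{\mathbb C}
\newcommand{\db}{\bar\partial}
\newcommand{\kk}{\langle\kappa\rangle}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks
\title{On the continuum limit of the discrete Calder\'on problem\\ on planar networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that solutions of the discrete Calder\'on problem converge to the solution of the continuous one. A disc with a $C^4$ conductivity $\sigma$, equal to one near the boundary, is measured through $n$ equally spaced electrodes that cover half of the boundary. For large $n$, every well-connected critical circular planar graph carries exactly one resistor network that fits these measurements. We show that each of its conductances, divided by an explicit weight, equals the value of $\sigma$ at an explicit point up to an error $O(1/n)$. The estimate is uniform over all edges and all such graphs, needs no smallness or symmetry of $\sigma$, and tolerates exponentially small noise. For this electrode model, it establishes the convergence of resistor network inversion in two dimensions. The proof rests on an exact $\db$ equation for finite networks.
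\end{abstract}

\section{Introduction}

The Calder\'on problem \cite{Cal} asks for a conductivity $\sigma$, given the Dirichlet-to-Neumann (DtN) map $\Lambda_\sigma$ of the equation $\nabla\cdot(\sigma\nabla u)=0$. In the plane it has a unique solution \cite{Na,BU,AP}. The discrete version asks for the conductances of a finite network, given its DtN matrix. Here uniqueness is known for square lattices \cite{CM}, for critical circular planar graphs \cite{CGV,CIM}, and, by recent work of Deng and Jin \cite{DJ}, for hypercubic lattices.

There is a natural way to join the two problems: measure a continuous body with $n$ electrodes, find the network that fits the data exactly, and let $n\to\infty$. This idea underlies the resistor network method of Borcea, Druskin, Guevara Vasquez and Mamonov \cite{BDG,BDMG,BDGM}, which estimates $\sigma$ by dividing the fitted conductances by those of a homogeneous body. Its convergence does not follow from the consistency of a difference scheme, because consistency errors are algebraic in $n$ and the inversion is exponentially unstable. Deng and Jin \cite{DJ} point out that no rigorous link between the discrete and the continuous uniqueness and stability theories is available. In this work we provide such a link in the plane.

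We first describe the measurements. Let $\DD\subset\CC$ be the unit disc. For $r_0\in(0,1)$ and $M>0$, let
\[
\mathcal A=\{\sigma>0:\ \|\log\sigma\|_{C^4(\overline\DD)}\le M,\ \ \sigma(z)=1\text{ for }|z|\ge r_0\}.
\]
Put $\omega=e^{i\pi/n}$. For $l\in\mathbb Z/2n\mathbb Z$, let $I_l\subset\partial\DD$ be the open arc of length $\pi/n$ centred at $\omega^l$. The arcs with even $l$ are perfectly conducting \emph{electrodes}, and those with odd $l$ are insulated \emph{gaps}. This is the shunt model. The symmetric $n\times n$ matrix $\Lambda_n(\sigma)$ that maps electrode voltages to electrode currents is given by
\begin{equation}\label{eq:shunt}
U^\top\Lambda_n(\sigma)U=\min\Big\{\int_\DD\sigma|\nabla u|^2:\ u\in H^1(\DD),\ u=U_l\text{ on }I_l\text{ for even }l\Big\}.
\end{equation}

Next we define the graphs. Take any edge-to-edge tiling of the regular $2n$-gon with vertices $\omega^l$ by rhombi of side $\delta=2\sin(\pi/2n)$. The tiles form $n$ strips, each joining two opposite sides of the polygon. Any two strips cross in exactly one tile, so there are $n(n-1)/2$ tiles. Colour the vertices alternately black and white, with the vertex $1$ black. Let $G$ be the graph formed by the black diagonals of the tiles, with boundary vertices $\omega^l$, $l$ even. By the duality between tilings and pseudoline arrangements \cite{El}, these are exactly the well-connected critical circular planar graphs of \cite{CGV,CIM}. They include the circular graphs of \cite{BDG} and the pyramidal pieces of the square lattice of \cite{BDMG}.

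For an edge $e$ of $G$, let $z_e$ be its midpoint, let $e^*$ be the other diagonal of its tile, and put
\[
\gamma^0_e=|e^*|/|e|.
\]
For conductances $\gamma_e>0$, the DtN matrix is defined by $(\Lambda_\gamma U)_p=\sum_{q\sim p}\gamma_{pq}(u_p-u_q)$, where $u$ extends $U$ and satisfies Kirchhoff's law at the interior vertices. We use the discrete uniqueness theorem of \cite{CGV,CIM}: \emph{on each such graph $G$, the map $\gamma\mapsto\Lambda_\gamma$ is injective.}

Our main result is the following convergence theorem.

\begin{theorem}[Convergence]\label{thm:main}
There are positive constants $n_0,C_0,C$, depending only on $r_0$ and $M$, with the following property. Let $n\ge n_0$, let $G$ be any graph as above, and let $\sigma\in\mathcal A$. Let $\Lambda$ be a real symmetric matrix with zero row sums such that
\begin{equation}\label{eq:noise}
\|\Lambda-\Lambda_n(\sigma)\|\le e^{-C_0n}.
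\end{equation}
Then there is exactly one positive $\gamma$ on $G$ with $\Lambda_\gamma=\Lambda$, and
\begin{equation}\label{eq:main}
\Big|\frac{\gamma_e}{\gamma^0_e}-\sigma(z_e)\Big|\le\frac Cn\qquad\text{for every edge $e$ of $G$.}
\end{equation}
\end{theorem}

No averaging over edges is involved, and tiles with angles as small as $\pi/n$ are included. In particular, the position of each resistor in the disc, called the optimal grid in \cite{BDGM}, can be read off from the rhombic tiling. Since one network cannot approximate two different conductivities, we obtain the next result.

\begin{corollary}\label{cor:main}
Let $\sigma_1,\sigma_2\in\mathcal A$.
\begin{enumerate}
\item[(i)] If $n\ge n_0$ and $\|\Lambda_n(\sigma_1)-\Lambda_n(\sigma_2)\|\le e^{-C_0n}$, then $\|\sigma_1-\sigma_2\|_{L^\infty}\le C/n$.
\item[(ii)] If $\|\Lambda_{\sigma_1}-\Lambda_{\sigma_2}\|_{H^{1/2}\to H^{-1/2}}\le\epsilon$ with $0<\epsilon\le1/2$, then $\|\sigma_1-\sigma_2\|_{L^\infty}\le C/|\log\epsilon|$.
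\end{enumerate}
\end{corollary}

Part (i) says that $n$ electrodes determine $\sigma$ with an accuracy that is algebraic in $n$. Logarithmic stability as in (ii) is known \cite{BBR}; here it is obtained by passing through the network.

The proof of Theorem \ref{thm:main} connects the two kinds of excitations used in the two theories. The discrete theory uses potentials that vanish on a part of the graph. We attach these to $2n$ points on the boundary of a spectral disc and interpolate harmonically between them. The derivative of the interpolation has rank one, which yields an exact $\db$ equation for the network. Near the centre of the spectral disc, the interpolated excitations converge to the complex geometric optics solutions of the continuous theory.

We now turn to related works. Ingerman \cite{In} related discrete and continuous DtN maps for layered media, and Borcea, Druskin and Knizhnerman \cite{BDK} proved convergence on optimal grids for a one-dimensional inverse spectral problem. For conductivities depending on two variables, the evidence for convergence known to us is numerical \cite{BDG,BDMG,BDGM}. The mesh-uniform stability estimates of \cite{EG,LW} concern Schr\"odinger potentials in dimension at least three, where the principal part of the discrete operator is known. Harrach \cite{Ha} proved uniqueness from finitely many electrodes within finite-dimensional classes.

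Several of our tools are borrowed. Discrete holomorphic functions and exponentials on rhombic tilings come from \cite{Du,Ke,Me}. The description of the reference network in Lemma \ref{lem:V0} is a case of Galashin's boundary measurement formula \cite{Ga}, and $\Lambda_n(1)$ was computed by Blair-Stahn and Wilson \cite{BW}. Lemma \ref{lem:cont} is a form of the $\db$ method of \cite{Na,BU,AP}, and we use the similarity principle \cite{Ve} repeatedly. In the theory of integrable systems, $\db$ problems with rational factors are a known source of solutions of lattice equations \cite{BK}. The new ingredients are a scattering transform for a given DtN matrix and its asymptotic analysis for electrode data.

The paper is organized as follows. Section \ref{sec:strip} constructs the excitations and derives the $\db$ equation. Section \ref{sec:electrode} estimates the corresponding solutions and Green's functions of the electrode model. Section \ref{sec:proof} proves Theorem \ref{thm:main} and Corollary \ref{cor:main}. Section \ref{sec:disc} discusses the resulting algorithm and the scope of the theorem.

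Throughout, $n$ is large, and $C,c>0$ depend only on $r_0$, $M$ and fixed auxiliary radii. Area measure is written $d^2w$. The Cauchy transform $\mathcal Ch(z)=\frac1\pi\int\frac{h(w)}{z-w}\,d^2w$ is a right inverse of $\db$. Spaces of solutions are real vector spaces, and maps between them are real-linear.

\section{Strip excitations}\label{sec:strip}

This section is purely discrete. A function $\varphi$ on the vertices of the tiling, real at black and imaginary at white vertices, is \emph{$\gamma$-holomorphic} if
\begin{equation}\label{eq:CR}
\varphi(x_3)-\varphi(x_1)=i\gamma_e\big(\varphi(x_2)-\varphi(x_0)\big)
\end{equation}
for every tile $x_0x_1x_2x_3$, listed counterclockwise, with $e=x_0x_2$. Its real part is a potential satisfying Kirchhoff's law, and its imaginary part is a stream function for the current.

Write $\varphi_l=\varphi(\omega^l)$, and let $\mathcal B$ be the space of vectors $(\varphi_l)_{l\in\mathbb Z/2n\mathbb Z}$ with real even entries and imaginary odd entries. For a real symmetric $\Lambda$ with zero row sums, put
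\[
V(\Lambda)=\{\varphi\in\mathcal B:\ \varphi_{l+1}-\varphi_{l-1}=i(\Lambda\varphi_{\rm even})_l\text{ for even }l\}.
\]
This space has dimension $n+1$. Restriction to the boundary identifies the $\gamma$-holomorphic functions with $V(\Lambda_\gamma)$. The first lemma is the usual harmonic continuation \cite{CM}.

\begin{lemma}\label{lem:sweep}
If a $\gamma$-holomorphic function vanishes at the $n$ boundary vertices on one side of a strip, then it vanishes at all vertices on that side.
\end{lemma}
\begin{proof}
Rotate the polygon so that the strip joins two horizontal sides and the given part lies on its left. No tile in this part has a horizontal side, so each has a lower left and an upper left side. Consider an ascending path on which the function vanishes, initially the left boundary, and suppose that some tiles lie between it and the strip. The lowest side of the path that borders such a tile is a lower left side. A lower left side is followed on the path either by the upper left side of the same tile or by another lower left side. Hence some tile has three vertices on the path. By \eqref{eq:CR}, the function vanishes at the fourth. Move the path across this tile and repeat.
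\end{proof}

The sides of the tiles are the vectors $\delta\beta$ with $\beta\in\mathcal N=\{i\omega^{l+1/2}\}$. We call the points of $\mathcal N$ \emph{nodes}. They are the zeros of
\[
D(k)=1+(-1)^nk^{2n},
\]
and
\begin{equation}\label{eq:D}
c\min\{1,n\operatorname{dist}(k,\mathcal N)\}\le|D(k)|\le C\min\{1,n\operatorname{dist}(k,\mathcal N)\},\qquad|k|\le1.
\end{equation}
Each pair $\pm\beta$ belongs to one strip. For a vertex $x$, let $\mathcal N_x$ contain, from each pair, the vector that crosses the strip towards the side of $x$. Thus $\mathcal N_{\omega^l}=\{\beta:\Re(\beta\omega^{-l})>0\}$. Let $\varepsilon_x=1$ for black $x$ and $\varepsilon_x=-1$ for white $x$. Then
\begin{equation}\label{eq:labels}
\sum_{\beta\in\mathcal N_x}\beta=\frac{2x}\delta,\qquad\sum_{\beta\in\mathcal N_x}\beta^2=0,\qquad\prod_{\beta\in\mathcal N_x}\beta=\varepsilon_x.
\end{equation}
Indeed, these identities hold at $x=1$, and a step $\delta\beta$ replaces $-\beta$ by $\beta$. Define
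\[
E_x(k)=\prod_{\beta\in\mathcal N_x}(1+\beta k),\qquad(\mathcal E_k\zeta)(x)=\tfrac12\big(\zeta E_x(k)+\varepsilon_x\overline{\zeta E_x(k)}\big),\quad\zeta\in\CC.
\]
These polynomials satisfy
\begin{equation}\label{eq:Esym}
E_x(k)E_x(-k)=D(k),\qquad\varepsilon_x\overline{E_x(k)}=\bar k^nE_x(1/\bar k).
\end{equation}
By the $q$-binomial theorem,
\[
E_{\omega^l}(k)=\sum_{m=0}^nc_m\omega^{lm}k^m,\qquad c_m=c_{n-m}=\prod_{j=1}^m\frac{\sin((n-j+1)\pi/2n)}{\sin(j\pi/2n)}>0.
\]

\begin{lemma}\label{lem:V0}
The function $x\mapsto E_x(k)$ satisfies \eqref{eq:CR} with $\gamma=\gamma^0$, and $\mathcal E_k\zeta$ is $\gamma^0$-holomorphic. The space $V_0=V(\Lambda_{\gamma^0})$ consists of the vectors $(P(\omega^l))_l$, where $P(z)=\sum_{m=0}^nP_mz^m$ and $P_{n-m}=\overline{P_m}$.
\end{lemma}
\begin{proof}
At the vertices $z_e+\delta(\pm\beta\pm\beta')/2$ of a tile, $E_x$ is a common factor times $(1\pm\beta k)(1\pm\beta'k)$. The latter has difference quotient $2k/\delta$ along both diagonals. This gives \eqref{eq:CR}, which is preserved by $\varphi\mapsto\varepsilon\bar\varphi$. The boundary values of $\mathcal E_k\zeta$ correspond to $P_m=\frac12c_m(\zeta k^m+\overline{\zeta k^{n-m}})$. As $k$ and $\zeta$ vary, these span all the stated polynomials, which form a space of dimension $n+1$.
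\end{proof}

The nodes cut the unit circle into $2n$ arcs. If $\mu$ is the midpoint of such an arc, its \emph{window} is the set $\{l:\Re(\mu\omega^l)\le0\}$ of $n+1$ consecutive indices. For $\varphi\in\mathcal B$, let $\Pi_\mu\varphi$ be the element of $V_0$ that agrees with $\varphi$ on the window. It is given by Lagrange interpolation. The distances from one $2n$-th root of unity to the others are at most $2$ and have product $2n$, so $\|\Pi_\mu\|\le e^{Cn}$.

For $k\in\overline\DD\setminus\mathcal N$, let $\Pi_k$ be the bounded harmonic function of $k$ that equals $\Pi_\mu$ on the arc with midpoint $\mu$. It is a convex combination of the $\Pi_\mu$, and hence a projection onto $V_0$. Define
\[
\mathcal M_\varphi(k)=\sum_l\varphi_l\big(E_{\omega^{l+1}}(-k)-E_{\omega^{l-1}}(-k)\big),\qquad\ell_k(\varphi)=\frac{i\mathcal M_\varphi(k)}{2\pi kD(k)}.
\]
The polynomial $\mathcal M_\varphi$ contains only the powers $k,\dots,k^{n-1}$. By Lemma \ref{lem:V0} and the orthogonality of Fourier modes, it vanishes for $\varphi\in V_0$. The next identity is the basis of the whole argument.

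\begin{proposition}[Rank one]\label{prop:rank}
For $\varphi\in\mathcal B$ and $|k|<1$, the differential in $k$ is
\[
d(\Pi_k\varphi)=-\mathcal E_k\big(\ell_k(\varphi)\,dk\big).
\]
\end{proposition}
\begin{proof}
Fix a node $\alpha$, and write
\[
Z_\alpha=\{l:E_{\omega^l}(\alpha)=0\}=\{l:\Re(\alpha\omega^l)<0\}=\{s+1,\dots,s+n\}.
\]
The adjacent midpoints $\mu_+=\alpha\omega^{1/2}$ and $\mu_-=\alpha\omega^{-1/2}$ have windows $Z_\alpha\cup\{s\}$ and $Z_\alpha\cup\{s+n+1\}$. The vector $(\Pi_{\mu_+}-\Pi_{\mu_-})\varphi$ comes from a polynomial of degree at most $n$ and vanishes on $Z_\alpha$. Thus it equals $b\,(E_{\omega^l}(\alpha))_l$ for some $b\in\CC$.

Put $\varphi'=\varphi-\Pi_{\mu_-}\varphi$. This vector vanishes on the window of $\mu_-$, and $\varphi'_s=bE_{\omega^s}(\alpha)$. Since $E_{\omega^l}(-\alpha)=0$ for $l\notin Z_\alpha$,
\[
\mathcal M_\varphi(\alpha)=\mathcal M_{\varphi'}(\alpha)=bE_{\omega^s}(\alpha)E_{\omega^{s+1}}(-\alpha)=b\lim_{k\to\alpha}D(k)\frac{1+\bar\alpha k}{1-\bar\alpha k}=4nb.
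\]
The harmonic measure of the counterclockwise arc from $\alpha_1$ to $\alpha_2$ has $\partial_k$-derivative $\frac1{2\pi i}\big(\frac1{k-\alpha_2}-\frac1{k-\alpha_1}\big)$. Therefore
\[
\partial_k(\Pi_k\varphi)_l=-\frac1{8\pi in}\sum_{\alpha\in\mathcal N}\frac{\mathcal M_\varphi(\alpha)E_{\omega^l}(\alpha)}{k-\alpha}=\frac{\mathcal M_\varphi(k)E_{\omega^l}(k)}{4\pi ikD(k)}=-\tfrac12\ell_k(\varphi)E_{\omega^l}(k).
\]
The middle equality is a partial fraction expansion, since $\alpha D'(\alpha)=-2n$ and $\mathcal M_\varphi E_{\omega^l}/k$ has degree less than $2n$. The $d\bar k$ part of the differential is determined by $\Pi_k\varphi\in\mathcal B$.
\end{proof}

We call $\Lambda$ \emph{regular} if $\Pi_k:V(\Lambda)\to V_0$ is bijective for all $k\in\overline\DD\setminus\mathcal N$, with inverses bounded uniformly in $k$. In that case, define the excitations $\Phi_k\zeta\in V(\Lambda)$ and the \emph{scattering transform} $t$ of $\Lambda$ by
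\begin{equation}\label{eq:t}
\Pi_k\Phi_k\zeta=\mathcal E_k\zeta,\qquad\ell_k(\Phi_k\zeta)=t_0(k)\zeta+\overline{t(k)}\,\bar\zeta.
\end{equation}
The coefficient $t_0$ will play no role. Note that $t$ does not depend on the tiling.

\begin{proposition}[The $\db$ equation of a network]\label{prop:dbar}
Let $\Lambda_\gamma$ be regular. For every vertex $x$ there is a bounded continuous function $m_x$ on $\overline\DD\setminus\mathcal N$ such that
\begin{equation}\label{eq:dbar}
\db m_x=a_x\overline{m_x}\ \text{ in }\DD,\qquad m_x(0)=1,\qquad\Im m_x=0\ \text{ on }\partial\DD\setminus\mathcal N,
\end{equation}
where $a_x=\varepsilon_xt\,\overline{E_x}/E_x$. For $k\in\partial\DD\setminus\mathcal N$, the function $x\mapsto E_x(k)m_x(k)$ satisfies \eqref{eq:CR}.
\end{proposition}
\begin{proof}
Extend $\Phi_k\zeta$ to a $\gamma$-holomorphic function. Write its value at $x$ as $\frac12(\zeta\chi_x(k)+\varepsilon_x\overline{\zeta\chi_x(k)})$, and put $m_x=\chi_x/E_x$. Differentiating \eqref{eq:t} and using Proposition \ref{prop:rank} gives
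\[
d(\Phi_k\zeta)=\big(\Pi_k|_{V(\Lambda_\gamma)}\big)^{-1}d(\mathcal E_k\zeta)+\Phi_k(t_0\zeta\,dk)+\Phi_k(\bar t\,\bar\zeta\,dk).
\]
The first two terms depend only on the product $\zeta\,dk$. Comparing the coefficients of $\bar\zeta\,dk$ at $x$ gives $\db\chi_x=\varepsilon_xt\overline{\chi_x}$, which is the equation in \eqref{eq:dbar}. The function $\mathcal E_0\zeta$ is constant on each colour, so it is $\gamma$-holomorphic. Hence $\Phi_0=\mathcal E_0$ and $m_x(0)=1$.

Let $|k|=1$ and $\zeta=k^{-n/2}$. By \eqref{eq:Esym}, $\zeta E_x=\varepsilon_x\overline{\zeta E_x}$, so $\mathcal E_k(i\zeta)=0$. Thus $\Phi_k(i\zeta)=0$, that is, $\zeta\chi_x=\varepsilon_x\overline{\zeta\chi_x}$. It follows that $m_x(k)$ is real and that $(\Phi_k\zeta)(x)=\zeta E_x(k)m_x(k)$.

It remains to bound $m_x$ near a zero $\alpha$ of $E_x$. As $k\to\alpha$, the arcs not adjacent to $\alpha$ have harmonic measure $O(|k-\alpha|)$. So for $l\in Z_\alpha$,
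\[
(\Phi_k\zeta)_l=(\mathcal E_k\zeta)_l+O(|k-\alpha|)=O(|k-\alpha|),
\]
with constants that may depend on the network. The vertex $x$ lies on the same side of the strip of $\pm\bar\alpha$ as these $n$ boundary vertices. By Lemma \ref{lem:sweep}, the value at $x$ is a linear function of the values at them. Hence $\chi_x=O(|k-\alpha|)$.
\end{proof}

\section{Properties of the electrode model}\label{sec:electrode}

To estimate the scattering transform of $\Lambda_n(\sigma)$, we realize $\mathcal E_k$, $\ell_k$ and $\Pi_k$ inside the disc. A function $F$ satisfies the \emph{electrode conditions} if it is holomorphic in $\DD$ near $\partial\DD$ and continuous up to $\partial\DD$, with $\Re F$ constant on each electrode and $\Im F$ constant on each gap. Its trace $\varphi=\tr F\in\mathcal B$ lists the values of $\Re F$ on the electrodes and of $i\Im F$ on the gaps. At the \emph{corners} $\omega^{l+1/2}$ we have $F=\varphi_l+\varphi_{l+1}$.

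By two reflections, such an $F$ is a holomorphic function of $(z-z_0)^{1/2}$ near each corner $z_0$. Put $\varrho(z)=(1+z^{2n})^{1/2}$. Then $N=\varrho F'$ is bounded near the corners, and for $|\theta-l\pi/n|<\pi/2n$,
\[
dF=i^{l+1}e^{i(1-n/2)\theta}N(e^{i\theta})\,|2\cos n\theta|^{-1/2}\,d\theta.
\]
So the electrode conditions say that $e^{i(1-n/2)\theta}N(e^{i\theta})$ is real. Equivalently, $N$ continues across the circle by
\begin{equation}\label{eq:reflect}
N(z)=z^{n-2}\,\overline{N(1/\bar z)}.
\end{equation}
Since $\int_{I_l}dF=\varphi_{l+1}-\varphi_{l-1}$, we also obtain
\begin{equation}\label{eq:zero}
\varphi_{l+1}=\varphi_{l-1}\quad\Longrightarrow\quad N\text{ has a zero in }I_l.
\end{equation}
Let $F_0=1$, and for $1\le m\le n-1$ let
\[
F_m(z)=\frac1{b_m}\int_0^z\frac{w^{m-1}}{\varrho(w)}\,dw,\qquad b_m=\int_0^1\frac{s^{m-1}\,ds}{(1-s^{2n})^{1/2}}.
\]
Then $F_m(z)=z^m$ at the corners. Define
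\[
A(z,k)=\sum_{m=0}^{n-1}c_m\cos\Big(\frac{m\pi}{2n}\Big)k^mF_m(z),\qquad B(z,k)=\bar k^nA(z,1/\bar k).
\]
A prime on $A$ or $B$ denotes the derivative in the first variable.

\begin{lemma}\label{lem:model}
Let $\sigma\in\mathcal A$ and $q=\frac12\db\log\sigma$.
\begin{enumerate}
\item[(i)] The trace maps the continuous solutions of $\db F=q\overline F$ with the electrode conditions bijectively onto $V(\Lambda_n(\sigma))$.
\item[(ii)] We have $\Lambda_n(1)=\Lambda_{\gamma^0}$. If $\mathcal H\psi$ denotes the holomorphic function with trace $\psi\in V_0$, then $\mathcal H\mathcal E_k\zeta=\zeta A(\cdot,k)+\bar\zeta B(\cdot,k)$.
\item[(iii)] If $F$ satisfies the electrode conditions and $h=\db F$ is a bounded function or a point mass, then
\begin{equation}\label{eq:ell}
\ell_k(\tr F)=-\frac1{\pi kD(k)}\int\Big(h(w)A'(w,-k)+\overline{h(w)B'(w,-k)}\Big)\,d^2w.
\end{equation}
\end{enumerate}
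\end{lemma}
\begin{proof}
(i) For $F=\sigma^{1/2}u+i\sigma^{-1/2}v$, the equation reads $(v_y,-v_x)=\sigma\nabla u$. The minimizers in \eqref{eq:shunt} are the finite energy solutions with $u$ constant on each electrode and $v$ constant on each gap. The current through an electrode is the increment of $v$ along it. After the two reflections at a corner, finite energy and continuity are both equivalent to the singularity being removable.

(ii) If $F$ is holomorphic in $\DD$, then $N$ is a polynomial of degree at most $n-2$ by \eqref{eq:reflect}. So $F$ is a complex combination of $F_0,\dots,F_{n-1}$. Hence $\varphi_l+\varphi_{l+1}$ has only the Fourier modes $0,\dots,n-1$, and $\varphi$ has only the modes $0,\dots,n$. Thus $V(\Lambda_n(1))\subset V_0$, and the dimensions agree. Comparing corner values shows that $\mathcal H$ sends $(P(\omega^l))_l$ to $2\sum_{m<n}P_m\cos(m\pi/2n)F_m$. This gives the formula.

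(iii) For $H=\mathcal H\psi$, Stokes' theorem gives $\oint F\,dH=2i\int hH'$. Since $dH$ is imaginary on the electrodes and real on the gaps, the imaginary part of this identity yields
\[
\sum_l\varphi_l(\psi_{l+1}-\psi_{l-1})=2i\Re\int hH'\,d^2w.
\]
Apply it to both terms of $E_x(-k)=(\mathcal E_{-k}1)(x)-i(\mathcal E_{-k}i)(x)$.
\end{proof}

The growth of these solutions is governed by the weight
\[
W(y)=e^{\lambda\Theta(y)},\qquad\lambda=\frac{2n}\pi,\qquad\Theta(y)=\int_0^y\frac{\arctan s}s\,ds=y+O(y^3).
\]
Note that $W(-y)=1/W(y)$. A \emph{half-circle product} is a polynomial $Q(y)=\prod_{j=1}^m(1-y/y_j)$, $m\in\{n-2,n-1\}$, with one zero in each of $m$ consecutive arcs of length $\pi/n$ in the left half of the unit circle.

\begin{lemma}\label{lem:weight}
For each $r\in(0,1)$ there is $r'\in(r,1)$ such that the following hold for all half-circle products $Q$.
\begin{enumerate}
\item[(i)] $Q(y)=W(y)e^{O(|y|)}$ for $|y|\le r'$.
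\item[(ii)] Let $\frac12\le s\le1$ and $|y|\le rs$. Then $e^{cn}W(-r's)\le W(-rs)\le|W(y)|$. Moreover, $\int|W|\,|dy|\le C|W(y)|/n$ along some path from $-r's$ to $y$ in the closed disc of radius $r's$.
\item[(iii)] Let $H$ be holomorphic for $r'\le|y|<1$, with $|H'(y)|\le n|Q(y)|(1-|y|)^{-1/2}$. If $H$ has radial limit zero at a point $y_0\in\partial\DD$ with $|y_0+1|\le\pi/n$, then $|H(-r')|\le CW(-r)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The sum $\log Q(y)$ is a Riemann sum for $\frac n\pi\int_{-\pi/2}^{\pi/2}\log(1+ye^{i\theta})\,d\theta=\lambda\Theta(y)$. The integrand and its $\theta$-derivative are $O(|y|)$.

(ii) The function $y\Theta'=\arctan y$ maps $\DD$ conformally onto the strip $|\Re|<\pi/4$, so it is starlike. Hence $\Theta$ is univalent and maps each centred disc onto a convex set. This set is symmetric about the real axis, so $\Re\Theta$ is smallest at the leftmost point of the disc. This gives the inequalities. For the path, take the preimage of the segment from $\Theta(-r's)$ to $\Theta(y)$, along which $\Re\Theta$ increases at a rate bounded below.

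(iii) For $|u|=1$, the function $|1-su|^2/s=(1-s)^2/s+|1-u|^2$ decreases on $(0,1]$. Together with (i), this gives $|Q|\le C(r')^{-n/2}W(-r')$ on the segment from $y_0$ to $r'y_0$ and on the short arc from there to $-r'$. So $|H(-r')|\le Cn(r')^{-n/2}W(-r')$. Choose $r'$ so close to $1$ that $\frac2\pi(\Theta(r')-\Theta(r))>\frac12\log(1/r')$.
\end{proof}

From now on we write
\[
\nu=|k|+1/n,\qquad\eta=e^{-cn(1-|k|)},
\]
where $c$ may be decreased finitely many times. Note that $\eta\le C\nu$.

\begin{lemma}\label{lem:AB}
Let $r<1$. For $|z|\le r$ and $|k|\le1$,
\[
\frac{A(z,k)}{W(zk)}=1+O(\nu),\quad\frac{A'(z,k)}{\lambda kW(zk)}=1+O(\nu),\quad\frac{B(z,k)}{W(zk)}=O(\eta),\quad\frac{B'(z,k)}{\lambda kW(zk)}=O(\eta).
\]
\end{lemma}
\begin{proof}
We have $A'(z,k)=kp(zk)/\varrho(z)$, where $p$ is a polynomial of degree $n-2$ and
\[
p(0)=\cot(\pi/2n)/b_1=\lambda(1+O(1/n)).
\]
For a node $\alpha$, the function $2\alpha^{-n/2}A(\cdot,\alpha)=\mathcal H\mathcal E_\alpha(\alpha^{-n/2})$ has trace zero on $Z_\alpha$. By \eqref{eq:zero}, $p/p(0)$ is a half-circle product, with zeros $y_j$. Lemma \ref{lem:weight}(i) gives the estimate for $A'$. The estimate for $B'$ follows from
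\[
\Big|\frac{B'}{A'}\Big|=\prod_{j=1}^{n-2}\Big|\frac{\bar k-z/y_j}{1-kz/y_j}\Big|\le\big(1-c(1-|k|)\big)^{n-2}.
\]

The function $y\mapsto A(y/\alpha,\alpha)$ vanishes at a point of the circle within $\pi/n$ of $-1$, corresponding to a corner. By Lemma \ref{lem:weight}(iii) and (ii), it is $O(|W(y)|)$ for $|y|\le r$. For any other $k$ with $|k|=1$,
\[
A(y/k,k)-A(y/\alpha,\alpha)=\int_0^yp(s)\Big(\frac1{\varrho(s/k)}-\frac1{\varrho(s/\alpha)}\Big)ds=O\big(nr^{2n}|W(y)|\big),
\]
because $|s|^{2n}|W(s)|$ increases along rays. So $|A|=|B|\le C|W(zk)|$ for $|k|=1$. Both $A/W(zk)$ and $\overline B/W(zk)$ are holomorphic in $k$, so they are bounded for $|k|\le1$. Since $A(z,0)=1$, the Schwarz lemma gives the estimate for $A$.

As $r$ was arbitrary, the bounds obtained so far also hold for $|z|\le r'$. For $|k|\ge\frac12$, integrate the derivative of $y\mapsto B(y/k,k)$ along the path of Lemma \ref{lem:weight}(ii) with $s=|k|$. This gives $|B|\le CW(-r'|k|)+C\eta|W(zk)|\le C\eta|W(zk)|$. The maximum principle extends this estimate to $|k|\le\frac12$, after halving $c$.
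\end{proof}

Next we construct the Green's function associated with $\Pi_k$. For $w\in\DD$ and $h\in\CC$, let $N_0$ be the principal part at $w$ of $-h\varrho(z)/(\pi(z-w)^2)$. Let $F_{w,h}$ be the primitive of $\big(N_0(z)+z^{n-2}\overline{N_0(1/\bar z)}\big)/\varrho(z)$ for which the holomorphic function $F_{w,h}-h/(\pi(z-w))$ vanishes at $z=0$. It satisfies the electrode conditions by \eqref{eq:reflect}. Define
\[
\Gamma_k(z,w)h=\big(F_{w,h}-\mathcal H\Pi_k\tr F_{w,h}\big)(z).
\]
Suppose that $F$ is continuous, satisfies the electrode conditions, and has bounded $h=\db F$. Then $F-\int F_{w,h(w)}\,d^2w$ is holomorphic, so it is annihilated by $1-\mathcal H\Pi_k\tr$. Therefore
\begin{equation}\label{eq:rep}
F=\mathcal H\Pi_k\tr F+\int\Gamma_k(\cdot,w)h(w)\,d^2w.
\end{equation}
The next result shows that $\Gamma_k$ behaves like Faddeev's kernel $e^{\lambda k(z-w)}/(\pi(z-w))$, with $W$ in place of the exponential.

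\begin{proposition}\label{prop:green}
Let $r<1$, $k\in\overline\DD\setminus\mathcal N$ and $h_1=h/W(wk)$. Then
\[
\Gamma_k(z,w)h=W(zk)\Big[\Big(\frac1{\pi(z-w)}+R_1(z,w)\Big)h_1+R_2(z,w)\overline{h_1}\Big],
\]
where $R_1$ is holomorphic in $(z,w)$ and $R_2$ is holomorphic in $(z,\bar w)$. For $|z|,|w|\le r$ we have $R_1=O(\nu)$ and $R_2=O(\eta)$.
\end{proposition}
\begin{proof}
The regular part and the corner values of $F_{w,h}$ have the form $hX_1(w)+\overline{hX_2(w)}$ with $X_1,X_2$ holomorphic. Real-linear maps preserve this form, which gives the stated holomorphy. For the estimates, assume $|h|=1$ and put $Y(k)=W(zk)/W(wk)$.

\emph{Step 1: $k=\mu$ is the midpoint of an arc.} Let $|w|\le r$ and $F=\Gamma_\mu(\cdot,w)h$. The trace of $F$ vanishes on a window. By \eqref{eq:reflect} and \eqref{eq:zero},
\[
\varrho(z)F'(z)=\frac{Q(\mu z)P(z)}{(z-w)^2(1-\bar wz)^2},
\]
where $Q$ is a half-circle product of degree $n-1$, $\deg P\le3$, and $z^3\overline{P(1/\bar z)}$ is a unimodular multiple of $P$. A cubic with this symmetry and a double zero at $w$ also has a double zero at $1/\bar w$ (possibly infinite), so it vanishes. By compactness, the coefficients of $P$ are at most $C(|P(w)|+|P'(w)|)$. Since $(z-w)^2F'=-h/\pi+O((z-w)^2)$, Lemma \ref{lem:weight}(i) shows that they are $O(n/|W(\mu w)|)$.

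Now Lemma \ref{lem:weight}(iii) gives $|F(-r'/\mu)|\le CW(-r)/|W(\mu w)|$. The function
\[
R(z)=F(z)-\frac{hW(\mu z)}{\pi(z-w)W(\mu w)}
\]
is holomorphic. The quotient $R'(z)/W(\mu z)$ is $O(n/|W(\mu w)|)$ on $|z|=r'$, and hence inside this circle. Lemma \ref{lem:weight}(ii) yields $|R(z)|\le C|Y(\mu)|$ for $|z|\le r$.

\emph{Step 2: $|k|\ge1-1/(2n)$.} By the maximum principle in $z$ and $w$, it suffices from now on to take $|w|=r$ and $|z|=(1+r)/2$. Step 1, applied with the larger radius, gives $|\Gamma_\mu(z,w)h|\le C|Y(\mu)|$. By Proposition \ref{prop:rank}, \eqref{eq:ell} and Lemma \ref{lem:AB},
\begin{equation}\label{eq:dG}
d\big(\Gamma_k(z,w)h\big)=A\,\ell\,dk+B\,\overline{\ell\,dk},\qquad\ell=\frac\lambda{\pi D(k)}\Big((1+O(\nu))h_1+O(\eta)\overline{h_1}\Big).
\end{equation}
In particular, the gradient in $k$ is $O(n|Y|/|D|)$. If $k$ is within $1/n$ of a node, join it to the unit circle along a circular arc centred at that node. Otherwise join it to the circle radially. In both cases $\int n|D|^{-1}|dk|\le C$ by \eqref{eq:D}. At the endpoint, $\Gamma$ equals $\Gamma_\mu$ for a midpoint $\mu$ with $|\mu-k|\le C/n$. Since $|Y|$ changes by a bounded factor over such distances, $|\Gamma_k(z,w)h|\le C|Y(k)|$. This is the claim in this range of $k$.

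\emph{Step 3: $|k|<1-1/(2n)$.} Here $1/D=1+O(\nu)$, and $Y'=\lambda(z-w)(1+O(\nu))Y$. Consider $\Gamma_k(z,w)h-Y(k)h/(\pi(z-w))$. By \eqref{eq:dG}, its coefficient of $h$ has gradient $O(n\nu|Y|)$, and its coefficient of $\bar h$ has gradient $O(n\eta|Y|)$.

The $k$-derivative of $\Theta(zk)-\Theta(wk)$ is $(\arctan zk-\arctan wk)/k$. It is bounded away from zero, since $\arctan$ is univalent. Follow the unit speed path $k_s$ of steepest descent of $|Y|$, starting at $k$. Then $|Y(k_s)|\le e^{-c_1ns}|Y(k)|$ for some $c_1>0$. The path reaches the region of Step 2 after a finite length, which is at least $1-|k|-1/(2n)$. There both coefficients are $O(|Y(k_s)|)=O(\eta(k)|Y(k)|)$. Along the path, $\nu(k_s)\le\nu(k)+s$ and $\eta(k_s)\le\eta(k)e^{cns}$, and we may take $c\le c_1/2$. Integrating the gradients shows that the two coefficients at $k$ are $O(\nu|Y|)$ and $O(\eta|Y|)$.
\end{proof}

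\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

The proof has two steps. First we show that the scattering transform of the measured matrix is close to that of $\sigma$. Then we solve \eqref{eq:dbar} asymptotically and read off each conductance from \eqref{eq:CR}. Fix $\sigma\in\mathcal A$, and put $\kappa=\lambda k$ and $\kk=1+|\kappa|$.

\subsection{Extract the scattering transform from the electrode data}

Let $K=\{|z|\le(1+r_0)/2\}$. Let $F$ be a solution as in Lemma \ref{lem:model}(i), and write $F=W(zk)g$. By \eqref{eq:rep} and \eqref{eq:ell},
\begin{equation}\label{eq:LS}
g=f+T(q\vartheta\bar g)\ \text{ on }K,\qquad\ell_k(\tr F)=\frac\lambda{D(k)}J(q\vartheta\bar g).
\end{equation}
Here $f=\mathcal H\Pi_k\tr F/W(zk)$, $\vartheta=\overline{W(zk)}/W(zk)$, and
\[
Th=\mathcal Ch+\int(R_1h+R_2\bar h)\,d^2w,\qquad Jh=\frac1\pi\int\big((1+L_1)h+L_2\bar h\big)\,d^2w.
\]
By Lemma \ref{lem:AB}, $L_1=O(\nu)$ is holomorphic and $L_2=O(\eta)$ is antiholomorphic. By Cauchy's estimates, the bounds for $R_j$, $L_j$, $A/W$ and $B/W$ also hold in $C^3$ on $K$.

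We consider the integral equation in \eqref{eq:LS} with three sets of data.
\begin{itemize}
\item The \emph{full problem} has $f=(\zeta A+\bar\zeta B)/W(zk)$.
\item The \emph{reduced problem} is obtained from it by replacing $B$, $R_2$ and $L_2$ by zero.
\item The \emph{limit problem} has $f=\zeta$, $\vartheta=e^{\overline{\kappa z}-\kappa z}$ and $R_j=L_j=0$, for any $\kappa\in\CC$.
\end{itemize}
Let $\tau_n(k)$ and $\tau(\kappa)$ be the coefficients of $\bar\zeta$ in $J(q\vartheta\bar g)$ for the full and the limit problem.

\begin{lemma}\label{lem:osc}
In all three cases, the equation is uniquely solvable for every $f\in C(K)$, with $\|g\|_\infty\le C\|f\|_\infty$. Moreover,
\[
|\tau(\kappa)|\le C\kk^{-3},\qquad|\tau_n(k)|\le C\kk^{-3}+C\eta\kk^{-1},
\]
and $|\tau_n(k)-\tau(\kappa)|\le Cn^{-1}\kk^{-2}$ for $|\kappa|\le\sqrt n$.
\end{lemma}
\begin{proof}
\emph{Step 1: invertibility.} The operator $\mathcal Kg=T(q\vartheta\bar g)$ is uniformly bounded from $C(K)$ to $C^{1/2}(K)$. By the holomorphy of the kernels, $T\db v=v$ and $J\db v=0$ for $v\in C^1$ supported in the interior of $K$. The function $\Xi=\db\vartheta/\vartheta$ equals $\overline{\kappa\Theta'(zk)}$ or $\bar\kappa$, so $\|1/\Xi\|_{C^3}\le C/|\kappa|$. We integrate by parts using
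\begin{equation}\label{eq:ibp}
\vartheta v=\db(\vartheta v/\Xi)-\vartheta\,\db(v/\Xi).
\end{equation}
This gives $\|\mathcal Kg\|_\infty\le C\kk^{-1}\|g\|_{C^1}$. Mollifying at scale $\kk^{-1}$, we obtain $\|\mathcal K^2\|\le C\kk^{-1/2}$ on $C(K)$. So $1\pm\mathcal K$ are uniformly invertible for $|\kappa|\ge\kappa_0$, with $\kappa_0$ fixed.

For $|\kappa|\le\kappa_0$, the three operators differ by $O(1/n)$, so it suffices to treat the limit problem. There $v=g-f$ extends to the plane, vanishes at infinity, and solves $\db v=bv+q\vartheta\bar f$ with $|b|\le|q|$. By Liouville's theorem, $v=e^{\mathcal Cb}\mathcal C(e^{-\mathcal Cb}q\vartheta\bar f)$. Hence $\|g\|_\infty\le C\|f\|_\infty$, and the Fredholm alternative gives existence. The same applies with $-q$ in place of $q$.

\emph{Step 2: decay.} Let $X$ be $C(K)$ with the norm
\[
\|u\|_X=\inf\Big\{\sum_{j=0}^3\kk^j\|u_j\|_{C^{3-j}(K)}:\ u=\sum_{j=0}^3u_j\Big\}.
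\]
Thus $\|u\|_\infty\le\|u\|_X\le\kk^3\|u\|_\infty$. Applying \eqref{eq:ibp} $3-j$ times to $q\bar u_j$ gives
\[
\vartheta q\bar u=\db(\vartheta v)+v',\qquad\kk\|v\|_X+\kk^3\|v'\|_\infty\le C\|q\|_{C^3}\|u\|_X,
\]
with $v\in C^1$ and $v'$ supported in $|z|\le r_0$. (For $|\kappa|\le1$ take $v=0$.) Define $\mathcal Pu=T(q\bar u)$ and $\mathcal Qu=\bar\vartheta\,T(\vartheta q\bar u)=v+\bar\vartheta\,Tv'$. The operator $\mathcal P$ is bounded on each $C^m(K)$, $0\le m\le3$. Hence
\begin{equation}\label{eq:X}
\|\mathcal Pu\|_X+\|\mathcal Qu\|_X+\kk\|\mathcal Qu\|_\infty+\kk^3|J(\vartheta q\bar u)|\le C\|q\|_{C^3}\|u\|_X.
\end{equation}
Since $\mathcal K^2=\mathcal{PQ}$ and $\|\mathcal K^{12}\|\le C\kk^{-3}$ on $C(K)$, the operator
\[
(1-\mathcal K^2)^{-1}=\sum_{j=0}^5\mathcal K^{2j}+\mathcal K^{12}(1-\mathcal K^2)^{-1}
\]
is uniformly bounded on $X$. Put $u=(1-\mathcal K^2)^{-1}f$. Then $g=u+\vartheta\mathcal Qu$, and for $|\zeta|=1$,
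\[
J(q\vartheta\bar g)=J_1+J_2,\qquad J_1=J(\vartheta q\bar u)=O(\kk^{-3}),\qquad J_2=J(q\overline{\mathcal Qu})=O(\kk^{-1}).
\]

\emph{Step 3: comparison.} Each expression in \eqref{eq:X} is linear in $q$ and in $T$ or $J$. So the resolvent identity on $X$ has the following consequence. If two of our problems have the same $\vartheta$, and their data $f,q,R_j,L_j$ differ by at most $\epsilon$ in $C^3$, then their values of $J_1$ differ by $O(\epsilon\kk^{-3})$ and their values of $J_2$ by $O(\epsilon\kk^{-1})$.

In the reduced and limit problems, $\mathcal P$ and $\mathcal Q$ are antilinear and $J$ is complex-linear. So $J_1$ is antilinear in $\zeta$ and $J_2$ is linear in $\zeta$. This proves the bound for $\tau$. The full and reduced data differ by $O(\eta)$, which proves the bound for $\tau_n$.

Finally, let $|\kappa|\le\sqrt n$. The quotient of the two choices of $\vartheta$ is $1+O(n|k|^3)=1+O(\kk/n)$ in $C^3$, and we absorb it into $q$. Then the reduced and limit data differ by $O(\kk/n)$, and $\eta$ is exponentially small. This gives the last estimate.
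\end{proof}

Put $t_\infty(k)=\lambda\overline{\tau(\lambda k)}$ for $k\in\CC$, so that $|t_\infty|\le Cn\kk^{-3}$.

\begin{proposition}\label{prop:t}
If $C_0$ is large enough, every $\Lambda$ as in Theorem \ref{thm:main} is regular, and its scattering transform satisfies
\[
|t|\le C\,\frac{n\kk^{-3}+\eta}{|D|}\ \text{ in }\DD,\qquad|t-t_\infty|\le C\kk^{-2}\ \text{ for }|\kappa|\le\sqrt n.
\]
\end{proposition}
\begin{proof}
First let $\Lambda=\Lambda_n(\sigma)$ and $\varphi=\tr F\in V(\Lambda)$. By \eqref{eq:LS} and Lemma \ref{lem:osc}, $|F|\le e^{Cn}|\Pi_k\varphi|$ on $K$. Taking the trace of \eqref{eq:rep} gives $|\varphi|\le e^{Cn}|\Pi_k\varphi|$. Since $\dim V(\Lambda)=\dim V_0$, the matrix $\Lambda$ is regular. For $\varphi=\Phi_k\zeta$, equation \eqref{eq:LS} is the full problem. Hence $\bar t=\lambda\tau_n/D$, and Lemma \ref{lem:osc} gives both estimates.

For general $\Lambda$, keeping the even entries and $\varphi_1$ fixed defines a bijection $V(\Lambda_n(\sigma))\to V(\Lambda)$. It differs from the identity by at most $Cn^2e^{-C_0n}$. The norms of $\Pi_k$, of its inverse on $V(\Lambda_n(\sigma))$, of $\mathcal E_k$ and of $D(k)\ell_k$ are all at most $e^{Cn}$. So for large $C_0$, a Neumann series shows that $\Lambda$ is regular and that $t$ changes by at most $n^{-2}/|D|$. Since $\kk\le Cn$, both estimates persist.
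\end{proof}

The function $t_\infty$ determines $\sigma$ by the classical $\db$ method. We include the short proof to fix the normalization.

\begin{lemma}\label{lem:cont}
Let $|x|\le1$, $\varepsilon=\pm1$ and $a_\infty=\varepsilon t_\infty e^{\overline{\kappa x}-\kappa x}$. There is a continuous function $s_\infty$ of $k\in\CC$ with
\[
s_\infty=\mathcal C\big(a_\infty e^{-2i\Im s_\infty}\big),\qquad e^{s_\infty(0)}=\sigma(x)^{\varepsilon/2}.
\]
\end{lemma}
\begin{proof}
Let $g$ solve the limit problem, extended to the plane by its equation. Then $F=\Psi_\kappa\zeta:=e^{\kappa z}g$ solves
\[
F(z)=\zeta e^{\kappa z}+\frac1\pi\int\frac{e^{\kappa(z-w)}}{z-w}q(w)\overline{F(w)}\,d^2w.
\]
The $\kappa$-derivative of the kernel is $e^{\kappa z}e^{-\kappa w}/\pi$. Hence $d(\Psi_\kappa\zeta)$ equals $\Psi_\kappa(\tau\bar\zeta\,d\kappa)$ plus terms that depend only on $\zeta\,d\kappa$. Write $F(x)+\varepsilon\overline{F(x)}=\zeta\chi+\varepsilon\overline{\zeta\chi}$. As in Proposition \ref{prop:dbar}, $m=e^{-\kappa x}\chi$ satisfies $\db_km=a_\infty\bar m$.

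At $\kappa=0$ the solution is $\sigma^{1/2}\Re\zeta+i\sigma^{-1/2}\Im\zeta$, so $m(0)=\sigma(x)^{\varepsilon/2}$. As $\kappa\to\infty$, we have $\mathcal C(q\vartheta)\to0$ uniformly by \eqref{eq:ibp}. Thus $g\to\zeta$ and $m\to1$. By Liouville's theorem, $m=e^{s_\infty}$ with $s_\infty=\mathcal C(a_\infty\bar m/m)$. Here and below, $\bar m/m$ is set to $1$ at any zero of $m$.
\end{proof}

\subsection{Edge-by-edge reconstruction of conductivity}

In this part, $\Lambda$ is as in Theorem \ref{thm:main}, and we assume for the moment that $\Lambda=\Lambda_\gamma$ for a positive $\gamma$. Define
\[
Sf(k)=\frac1\pi\int_\DD\Big(\frac{f(\xi)}{k-\xi}+\frac{k\overline{f(\xi)}}{1-k\bar\xi}\Big)d^2\xi,\qquad\mathcal I[f](k)=\int\frac{|f(\xi)|}{|k-\xi|}\,d^2\xi.
\]
Then $\db Sf=f$ in $\DD$, $Sf$ is real on $\partial\DD$, and $|Sf|\le\mathcal I[f]$. Split $a_x=a_x^{\rm in}+a_x^{\rm out}$ into its parts on $|k|\le\frac12$ and on $\frac12<|k|<1$. Let $a_\infty$ and $s_\infty$ be as in Lemma \ref{lem:cont}, with $\varepsilon=\varepsilon_x$.

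For $|\kappa|\le\sqrt n$, the identities \eqref{eq:labels} give
\[
\log E_x(k)=2xk/\delta+O(n|k|^3)=\kappa x+O(\kk/n).
\]
So Proposition \ref{prop:t} yields $|a_x^{\rm in}-a_\infty|\le C\kk^{-2}$ there, while $|a_x^{\rm in}|+|a_\infty|\le Cn\kk^{-3}$ everywhere. Passing to the variable $\kappa$, we obtain
\begin{equation}\label{eq:in}
\mathcal I[a_x^{\rm in}]\le C,\qquad\mathcal I[a_x^{\rm in}-a_\infty]\le C/n.
\end{equation}

For the outer part, let $\varpi=(\eta+n^{-2})|D|^{-3/2}$ on $\frac12<|k|<1$, and $\varpi=0$ elsewhere. Then $|a_x^{\rm out}|\le C|D|^{1/2}\varpi\le C\varpi$, and
\begin{equation}\label{eq:out}
\mathcal I[\varpi]\le\frac{C\log n}{n|D|^{1/2}}\ \text{ on }\overline\DD,\qquad\mathcal I[\varpi]\le\frac Cn\ \text{ for }|k|\le\tfrac12.
\end{equation}
To see this, cut the disc into squares of side $1/n$ and use \eqref{eq:D}. A square at distance about $j/n$ from the circle has $\int\varpi\le Cn^{-2}(e^{-cj}+n^{-2})$. Summing over the squares not adjacent to $k$ gives $O(n^{-1}\log n)$, or $O(1/n)$ if $|k|\le\frac12$. The remaining squares contribute $O(n^{-1}|D(k)|^{-1/2})$.

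\begin{proposition}\label{prop:m}
Let $|k_0|=1$ and $\operatorname{dist}(k_0,\mathcal N)\ge1/(10n)$. For every vertex $x$,
\[
m_x(k_0)=\sigma(x)^{-\varepsilon_x/2}\exp\big(Sa_x^{\rm out}(k_0)+O(1/n)\big).
\]
If $x$ and $y$ are joined by a side of a tile, then $Sa_x^{\rm out}(k_0)-Sa_y^{\rm out}(k_0)=O(1/n)$.
\end{proposition}
\begin{proof}
Put $s=S(a_x\overline{m_x}/m_x)$. Near a node $\alpha$ we have $|a_x|\le C/(n|k-\alpha|)$. So $|s|\le(C/n)\log(1/|k-\alpha|)+O(1)$ as $k\to\alpha$. The function $m_xe^{-s}$ is therefore holomorphic, real on $\partial\DD\setminus\mathcal N$, and $O(|k-\alpha|^{-1/2})$ at each node. By reflection it is a real constant. Hence
\[
m_x=e^{s-s(0)},\qquad s=S(a_xe^{-2i\Im s}).
\]

Put $\rho=S(a_x^{\rm out}e^{-2i\Im s})$ and $\tilde s=S(a_\infty e^{-2i\Im s_\infty})$. The bound $|a_\infty|\le Cn\kk^{-3}$ implies that $\tilde s=s_\infty+O(1/n)$ on $\overline\DD$, and that $s_\infty=O(1/n)$ for $|k|\ge\frac12$. The function $s-\rho-\tilde s$ is continuous on $\overline\DD$ and real on the circle. Let $s_1\in\mathbb R$ be its value at $k=1$, and put $v=s-\rho-\tilde s-s_1$. By \eqref{eq:out}, $\rho=O(1/n)$ on the support of $a_x^{\rm in}$. Thus
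\[
|\db v|\le|a_x^{\rm in}-a_\infty|+2|a_x^{\rm in}|\,|\Im(s-s_\infty)|\le|a_x^{\rm in}-a_\infty|+\frac Cn|a_x^{\rm in}|+2|a_x^{\rm in}|\,|v|.
\]
By \eqref{eq:in}, we can write $\db v=bv+f$ with $\mathcal I[b]\le C$ and $\mathcal I[f]\le C/n$. The function $ve^{-Sb}-S(fe^{-Sb})$ is holomorphic and real on the circle, so it is constant. Since $v(1)=0$, we conclude that $v=O(1/n)$. That is,
\[
s=\rho+s_\infty+s_1+O(1/n).
\]

This has two consequences. First, $s(k_0)-s(0)=\rho(k_0)-s_\infty(0)+O(1/n)$. Second, $|\Im s|\le Cn^{-1}|D|^{-1/2}\log n$ for $|k|\ge\frac12$. Using \eqref{eq:out} again,
\[
|\rho(k_0)-Sa_x^{\rm out}(k_0)|\le\frac{C\log n}n\,\mathcal I[\varpi](k_0)\le\frac{C\log^2n}{n^2}.
\]
Together with Lemma \ref{lem:cont}, this proves the first assertion.

If $y=x+\delta\beta$, then $\varepsilon_y=-\varepsilon_x$ and $E_y/E_x=(1+\beta k)/(1-\beta k)$. Therefore
\[
|a_x-a_y|=2|t|\,\frac{1-|k|^2}{|1-\beta^2k^2|}\le\frac C{n^2|D|}+\frac{C\eta^{1/2}}{n|1-\beta^2k^2|},\qquad\tfrac12<|k|<1,
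\]
where we used $(1-|k|)/|D|\le C(n^{-1}+1-|k|)$. The first term contributes $O(n^{-2})$ to $\mathcal I[\,\cdot\,](k_0)$. For the second, let $d(k)$ be the distance from $k$ to $\{k_0,\pm\bar\beta\}$. These three points are at least $1/(10n)$ apart, so the contribution is at most
\[
\frac Cn\int_\DD\frac{\eta^{1/2}\,d^2k}{d(k)\,(d(k)+1/n)}\le\frac Cn.
\]
The last inequality follows by rescaling $k$ by the factor $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first prove \eqref{eq:main} whenever $\Lambda=\Lambda_\gamma$. Let $x_0x_1x_2x_3$ be the tile of $e$, with side directions $\pm\beta$ and $\pm\beta'$. Choose $k_0\in\partial\DD$ with $|1+\beta k_0|=1/(10n)$. By Proposition \ref{prop:m}, there is a number $Z\ne0$ such that
\[
m_{x_j}(k_0)=Z\,\sigma(z_e)^{-\varepsilon_{x_j}/2}\big(1+O(1/n)\big),\qquad j=0,1,2,3.
\]
The nodes are at least $2/n$ apart. So at the two ends of either diagonal, suitably ordered, the values of $|E_x(k_0)|$ have ratio
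\[
\frac{|1+\beta k_0|\,|1\pm\beta'k_0|}{|1-\beta k_0|\,|1\mp\beta'k_0|}\le\frac12.
\]
Hence there is no cancellation in the differences below, however thin the tile. By Proposition \ref{prop:dbar} and Lemma \ref{lem:V0}, at $k=k_0$,
\[
\gamma_e=\frac{E_{x_3}m_{x_3}-E_{x_1}m_{x_1}}{i(E_{x_2}m_{x_2}-E_{x_0}m_{x_0})}=\sigma(z_e)\,\frac{E_{x_3}-E_{x_1}}{i(E_{x_2}-E_{x_0})}\big(1+O(1/n)\big)=\sigma(z_e)\gamma^0_e\big(1+O(1/n)\big).
\]

It remains to show that $\gamma$ exists. Join $\Lambda_{\gamma^0}=\Lambda_n(1)$ to $\Lambda_n(\sigma)$ by the path $\Lambda_n(\sigma^\theta)$, $0\le\theta\le1$, and continue along the segment to $\Lambda$. Since $\sigma^\theta\in\mathcal A$, every matrix on this path satisfies the hypothesis of the theorem. The map $\gamma\mapsto\Lambda_\gamma$ is continuous and injective, and the symmetric matrices with zero row sums form a space of the same dimension $n(n-1)/2$ as its domain. By invariance of domain, its image is open. For matrices on the path that lie in the image, \eqref{eq:main} confines $\gamma_e/\gamma_e^0$ to a fixed compact subset of $(0,\infty)$ when $n\ge n_0$. So these matrices also form a closed subset of the path, and the whole path lies in the image. Injectivity gives the uniqueness of $\gamma$.
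\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
(i) Apply Theorem \ref{thm:main} with $\Lambda=\Lambda_n(\sigma_1)$ to both conductivities. This gives $|\sigma_1(z_e)-\sigma_2(z_e)|\le C/n$ for all $e$. Every point of the disc is within $C/n$ of some $z_e$, and the conductivities are uniformly Lipschitz.

(ii) By \eqref{eq:shunt}, $U^\top\Lambda_n(\sigma_j)U$ is the minimum of $\langle\Lambda_{\sigma_j}f,f\rangle$ over boundary functions $f$ with electrode values $U$. A test function shows that this minimum is at most $Cn|U|^2$. So the minimizer satisfies $\|f\|_{H^{1/2}/\mathbb R}^2\le Cn|U|^2$. Using each minimizer as a competitor for the other problem gives $\|\Lambda_n(\sigma_1)-\Lambda_n(\sigma_2)\|\le Cn\epsilon$. For small $\epsilon$, apply (i) with $n=\lfloor|\log\epsilon|/(2C_0)\rfloor$. For the remaining $\epsilon$, enlarge $C$.
\end{proof}

\section{Reconstruction algorithm and discussions}\label{sec:disc}

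Theorem \ref{thm:main} justifies the following non-iterative procedure.
\begin{enumerate}
\item Measure the electrode matrix $\Lambda$, and choose any rhombic tiling of the regular $2n$-gon.
\item Solve $\Lambda_\gamma=\Lambda$ on its graph by the algebraic algorithm of \cite{CIM}.
\item On the tile of each edge $e$, output the constant $\gamma_e/\gamma_e^0$.
\end{enumerate}
Under \eqref{eq:noise}, the output differs from $\sigma$ by $O(1/n)$ uniformly on the polygon. For noise of size $\epsilon$, the choice $n=\lfloor|\log\epsilon|/C_0\rfloor$ gives the error $O(1/|\log\epsilon|)$. Thus the size of the network acts as a regularization parameter.

For example, let $n$ be odd and take the tiling made of $(n-1)/2$ concentric rings of $n$ tiles. Its graph is the circular network. In the $j$-th ring from the centre, $|z_e|=\sin(j\pi/n)+O(n^{-2})$, and \eqref{eq:main} reads
\[
\gamma_e=\big(\sigma(z_e)+O(1/n)\big)\times\begin{cases}\tan(j\pi/n),&\text{if $e$ is radial},\\ \cot(j\pi/n),&\text{if $e$ is angular}.\end{cases}
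\]
Since \eqref{eq:shunt} is conformally invariant, the theorem also applies to any smooth simply connected domain, with the electrodes and the points $z_e$ transported by a Riemann map.

Finally, we note the limits of the argument. The assumption that $\sigma=1$ near the boundary confines the estimates of Section \ref{sec:electrode} to compact sets. Perfect contacts, with electrodes and gaps of equal length, give the exact identity $\Lambda_n(1)=\Lambda_{\gamma^0}$. The theorem does not cover other electrode geometries, contact impedances, or the data used in \cite{BDG}, which are averages of $\Lambda_\sigma$ against fixed electrode profiles. The method is also two-dimensional, and we do not know whether a similar limit holds for the hypercubic lattices of \cite{DJ}.

\end{document}
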